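\documentclass[10pt,a4paper,reqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Vol}{Vol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\title[Subgroups of hyperbolic groups with large Dehn functions]{Finitely presented subgroups of hyperbolic groups with arbitrarily large Dehn functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every computable function $f$ we construct a hyperbolic group $G$ and a finitely presented subgroup $H<G$ whose Dehn function grows at least as fast as $f$. The groups $G$ are torsion-free, $3$-dimensional and virtually special. In particular, the Dehn functions of finitely presented linear groups have no common computable upper bound.
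\end{abstract}

\maketitle

\section{Introduction}

The Dehn function $\delta_H$ of a finitely presented group $H$ measures the cost of solving its word problem by applying relations. Its value at $n$ is the least $k$ such that every word of length at most $n$ which is trivial in $H$ is a product of at most $k$ conjugates of relators and their inverses. It is computable if and only if the word problem in $H$ is solvable. A wide range of functions occur as Dehn functions. Brady and Bridson \cite{BraBri} realised $n^{\alpha}$ for a dense set of exponents $\alpha\geq 2$, and Sapir, Birget and Rips \cite{SBR} realised fourth powers of a large class of time functions of Turing machines. Kharlampovich, Myasnikov and Sapir \cite{KMS} showed that the Dehn function of a residually finite group can exceed any given computable function.

At the other extreme, the groups with linear Dehn function are precisely the hyperbolic groups \cite{Gro}. Much less is known about their subgroups. Rips \cite{Rips} showed that finitely generated subgroups need not be finitely presented, while Gersten \cite{Ger} proved that in cohomological dimension two every finitely presented subgroup is again hyperbolic. Brady \cite{Bra} found the first finitely presented subgroup of a hyperbolic group whose Dehn function is not linear. Further examples are due to Lodha \cite{Lod}, Kropholler \cite{Kro}, Italiano, Martelli and Migliorini \cite{IMM}, Llosa Isenrich, Martelli and Py \cite{LIMP}, Llosa Isenrich and Py \cite{LloPy}, and Italiano, Migliorini and Ng \cite{IMN}.

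These examples are kernels of homomorphisms onto $\Z$. Kropholler and Llosa Isenrich \cite{KroLlo} asked whether this is forced, and constructed finitely presented kernels of homomorphisms onto $\Z^m$ for all $m$. From the point of view of Dehn functions, all of these groups are well behaved. Gersten and Short \cite{GerSho} proved that a finitely presented kernel of a homomorphism from a hyperbolic group onto a free group has polynomially bounded Dehn function, and Llosa Isenrich \cite{Llo} proved the same for free abelian quotients. It is therefore natural to ask if hyperbolicity imposes a polynomial bound, or any uniform bound, on the Dehn functions of all finitely presented subgroups. The problem of determining which Dehn functions occur has remained wide open, see for instance \cite{DanRil}, and we know of no superpolynomial example in the literature.

There is one obvious restriction. Finitely generated subgroups inherit solvability of the word problem, so these Dehn functions are computable. We prove that nothing else limits their growth. Here $f\preccurlyeq g$ means that $f(n)\leq Cg(Cn+C)+Cn+C$ for some constant $C$ and all $n$.

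\begin{theorem}\label{thm:Main}
For every computable function $f\colon \N\to\N$ there is a hyperbolic group $G$ and a finitely presented subgroup $H<G$ with $f\preccurlyeq\delta_H$. Moreover, $G$ has a finite $3$-dimensional classifying space and is virtually special.
\end{theorem}

By Gersten's theorem the dimension cannot be lowered. Since finite presentability and the growth type of the Dehn function are quasi-isometry invariants, the polynomial bounds above give the following answer to the question from \cite{KroLlo}.

\begin{corollary}\label{cor:Kernels}
There are finitely presented subgroups of hyperbolic groups which are not quasi-isometric to any finitely generated kernel of a homomorphism from a hyperbolic group onto a free or free abelian group.
\end{corollary}

A virtually special group has a finite index subgroup which embeds in a right-angled Artin group, and right-angled Artin groups are linear over $\Z$ \cite{HagWis}. We thus also obtain the following result.

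\begin{corollary}\label{cor:Linear}
For every computable function $f\colon\N\to\N$ there is a finitely presented subgroup $H$ of a right-angled Artin group, and hence of ${\rm SL}_d(\Z)$ for some $d$, with $f\preccurlyeq\delta_H$.
\end{corollary}

Subgroups of right-angled Artin groups with exponential Dehn function were constructed by Bridson \cite{Bri}. Corollary \ref{cor:Linear} shows that the large Dehn functions found in \cite{KMS} for residually finite groups already occur for linear groups. We do not know if the subgroup $H$ in Theorem \ref{thm:Main} can be chosen of type $F$, or if $G$ can be chosen independently of $f$.

The proof of Theorem \ref{thm:Main} has two parts. The main part turns $2$-spheres that are hard to fill in an arbitrary group $Q$ of type $F_3$ into loops that are hard to fill in a subgroup of a hyperbolic group. We start from a version of the Rips construction for $Q$. Its kernel is in general not finitely presented, but by the 1-2-3 Theorem \cite{BBMS,BHMS} its relators arise from a finite set by iterating finitely many substitutions. In the spirit of Higman \cite{Hig}, one can obtain a finitely presented group by adding stable letters which carry out these substitutions. Done directly, this destroys the hyperbolicity of the ambient group. We therefore first thicken the Rips complex. The thickened complex is a union of overlapping copies of one fixed complex, and it contains a far larger number of further copies in general position. We let each stable letter take a copy of the second kind to a copy of the first kind. This makes the splitting acylindrical, while still allowing us to derive all relators. In the second part we build suitable groups $Q$ from Conway's generalised Collatz maps \cite{Con}.

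\subsection*{Structure} In Section \ref{sec:Background} we define filling volumes, state the result relating them to Dehn functions, and collect the tools that we need. In Section \ref{sec:Thick} we construct our Rips complex and its thickenings. In Section \ref{sec:Subgroups} we use them to build the groups $H<G$. In Section \ref{sec:Collatz} we construct groups of type $F_3$ with large filling volumes and deduce Theorem \ref{thm:Main}.

\section{Filling volumes, fibre products and graphs of groups}\label{sec:Background}

Let $Q$ be a group of type $F_3$ and let $\langle S\mid R\rangle$ be a finite presentation of $Q$, where $S\neq\emptyset$ and the relators are non-empty reduced words. Its presentation complex is the $2$-skeleton of a classifying space $K$ with finitely many $3$-cells. We identify $\pi_2(K^{(2)})$ with the group of integral cellular $2$-cycles of the universal cover $\widetilde K$. The \emph{volume} $\Vol(z)$ of such a cycle is the least $\ell^1$-norm of an integral cellular $3$-chain with boundary $z$.

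An \emph{identity} is a formal product $\Pi=\prod_k u_kr_k^{\epsilon_k}u_k^{-1}$ which is trivial in the free group $F(S)$, where the $u_k$ are words in $S^{\pm1}$, $r_k\in R$ and $\epsilon_k=\pm1$. Its length is $|\Pi|=\sum_k(2|u_k|+|r_k|)$. It defines the $2$-cycle
\[
z(\Pi)=\sum_k\epsilon_k\, u_k\cdot\widetilde r_k,
\]
where $\widetilde r$ denotes the lift at the base point of the $2$-cell $r$. The main result behind our examples is the following. We prove it in Sections \ref{sec:Thick} and \ref{sec:Subgroups}.

\begin{theorem}\label{thm:Transfer}
Let $Q$ and $K$ be as above. There are a virtually special hyperbolic group $G$ with a finite $3$-dimensional classifying space, a finitely presented subgroup $H<G$ and an integer $C$ such that every identity $\Pi$ satisfies
\[
\Vol(z(\Pi))\leq C\cdot\delta_H\bigl(C^{|\Pi|}\bigr).
\]
\end{theorem}

The assumption that $Q$ is of type $F_3$ will be used through the asymmetric version of the 1-2-3 Theorem of \cite{BBMS}.

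\begin{theorem}[{Bridson, Howie, Miller and Short \cite{BHMS}}]\label{thm:123}
Let $\Gamma_1\to Q$ and $\Gamma_2\to Q$ be surjective homomorphisms from finitely presented groups onto a group of type $F_3$. If one of the two kernels is finitely generated, then the fibre product $\Gamma_1\times_Q\Gamma_2$ is finitely presented.
\end{theorem}

It implies that such a kernel has a finite endomorphic presentation in the sense of \cite{Bar}.

\begin{lemma}\label{lem:Substitutions}
Let $1\to N\to\Gamma\to Q\to1$ be exact, with $\Gamma$ finitely presented and $Q$ of type $F_3$. Let $\cA$ be a finite generating set of $N$ and let $\cB\subset\Gamma$ be a finite set whose image generates $Q$. For every letter $s\in\cB^{\pm1}$ choose an endomorphism $\Phi_s$ of $F(\cA)$ lifting the automorphism $x\mapsto sxs^{-1}$ of $N$. For a word $w=s_1\cdots s_k$ put $\Phi_w=\Phi_{s_1}\circ\dots\circ\Phi_{s_k}$. Then there is a finite set $\cR\subset F(\cA)$ such that
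\[
N=\langle \cA\mid \Phi_w(\rho),\ \rho\in\cR,\ w\mbox{ a word in }\cB^{\pm1}\rangle.
\]
\end{lemma}

\begin{proof}
The fibre product of $\Gamma\to Q$ and $F(\cB)\to Q$ is $N\rtimes F(\cB)$. It is presented on $\cA\sqcup\cB$ by the relations $sxs^{-1}=\Phi_s(x)$ for $s\in\cB^{\pm1}$ and $x\in\cA$, together with all relators of $N$. By Theorem \ref{thm:123} a finite set $\cR$ of relators of $N$ suffices. We enlarge $\cR$ so that it contains all $x^{-1}\Phi_s(\Phi_{s^{-1}}(x))$. Let $N'$ be the group defined by the presentation in the statement. The $\Phi_s$ induce an action of $F(\cB)$ on $N'$, and $N'\rtimes F(\cB)$ satisfies the defining relations of $N\rtimes F(\cB)$. Hence the natural map $N'\rtimes F(\cB)\to N\rtimes F(\cB)$ has an inverse, and $N'=N$.
\end{proof}

All our HNN extensions will have finitely many stable letters. We will twice use the following consequence of Britton's Lemma.

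\begin{lemma}\label{lem:Britton}
Consider an HNN extension of a group $A$ with stable letters $t_e$ inducing isomorphisms $\vartheta_e\colon A_e\to A'_e$. If $B\leq A$ satisfies $\vartheta_e(B\cap A_e)=B\cap A_e'$ for all $e$, then the subgroup generated by $B$ and the $t_e$ is the HNN extension of $B$ along the restrictions of the $\vartheta_e$.
\end{lemma}

\begin{proof}
A word which is reduced for the HNN extension of $B$ is also reduced for that of $A$.
\end{proof}

A graph of groups is \emph{acylindrical} if there is a $k$ such that no non-trivial element fixes a segment of length $k$ in the Bass--Serre tree pointwise. To prove that our groups are hyperbolic and virtually special we will use the following two results. Throughout, special means compact special in the sense of \cite{HagWis}.

\begin{theorem}[{Bestvina and Feighn \cite{BesFei}, Kapovich \cite{Kap}}]\label{thm:Combination}
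Let $G$ be the fundamental group of a finite acylindrical graph of hyperbolic groups in which every edge group is quasiconvex in the adjacent vertex groups. Then $G$ is hyperbolic and the vertex and edge groups are quasiconvex in $G$.
\end{theorem}

\begin{theorem}[{Agol \cite{Ago}, Wise \cite{Wis}}]\label{thm:Special}
Let $G$ be a hyperbolic group. Assume that $G$ is the fundamental group of a compact non-positively curved cube complex, or of a finite graph of virtually special groups whose edge groups are quasiconvex in $G$. Then $G$ is virtually special and its quasiconvex subgroups are separable.
\end{theorem}

\section{Thickenings of negatively curved square complexes}\label{sec:Thick}

In this section and the next we fix $Q=\langle S\mid R\rangle$ and $K$ as in Theorem \ref{thm:Transfer}. Subdividing the $2$-cells of $K$ by diagonals does not change volumes and multiplies the lengths of identities by at most a constant. We may thus assume that every relator has length at most $3$.

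\subsection{A Rips construction with links of girth five}

Negatively curved and cubical versions of the Rips construction are due to Wise \cite{Wis98} and Haglund and Wise \cite{HagWis}. We need a square complex whose links have no cycles of length less than $5$. To exclude such cycles we use arithmetic modulo a large prime, following the construction of the graphs in \cite{Lod,KroLlo}.

\begin{construction}\label{con:Rips}
Let $a$ be a new letter. A \emph{template} is one of the following words of length four:
\[
ss^{-1}aa,\qquad s^{-1}saa,\qquad sas^{-1}a\qquad (s\in S),\qquad\qquad ra^{4-|r|}\qquad(r\in R).
\]
To the four positions of each template we assign \emph{offsets} $c_1,\dots,c_4$, in such a way that all offsets of all templates are distinct powers of $10$. Let $p$ be a prime greater than ten times the largest offset. Then no non-trivial integral linear combination of offsets with coefficients of absolute value at most $4$ vanishes modulo $p$.

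Let $Z$ be the square complex with one vertex, with edges $a_j$ and $s_j$ for $s\in S$ and $j\in\Z/p\Z$, and with a square attached along
\[
(y_1)_{j+c_1}(y_2)_{j+c_2}(y_3)_{j+c_3}(y_4)_{j+c_4}
\]
for every template $y_1y_2y_3y_4$ and every $j\in\Z/p\Z$. Here $(s^{-1})_j$ stands for $s_j^{-1}$. We define $\kappa\colon Z\to K^{(2)}$ by collapsing the edges $a_j$, mapping $s_j$ to $s$, and mapping the squares with template $ra^{4-|r|}$ onto the $2$-cell $r$. The remaining squares are mapped into the $1$-skeleton, and we call them \emph{degenerate}. An \emph{$a$-word} is a word in the letters $a_j^{\pm1}$.
\end{construction}

\begin{lemma}\label{lem:Rips}
The complex $Z$ has the following properties.
\begin{enumerate}
\item The link of its vertex has girth at least $5$.
\item The map $\kappa_*\colon\pi_1(Z)\to Q$ is surjective and its kernel is generated by the $a_j$.
\item The cover of $Z$ corresponding to $\ker(\kappa_*)$ has a single hyperplane.
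\item There is a constant $C_1$ such that for every identity $\Pi$ there is an $a$-word of length at most $C_1^{|\Pi|}$ which bounds a singular disc in $Z$ whose image under $\kappa$ represents $z(\Pi)\in\pi_2(K^{(2)})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\Lambda$ be the graph with vertex set $\{a^{\pm1}\}\sqcup S^{\pm1}$ and with an edge from $y_k^{-1}$ to $y_{k+1}$ for each template and each $k\in\Z/4\Z$. The link is a $p$-fold cover of $\Lambda$, in which the lifts of this edge change the index by $c_{k+1}-c_k$. A cycle of length at most $4$ in the link projects to a cyclically reduced closed path in $\Lambda$ along which these changes add up to $0$ modulo $p$. By our choice of offsets, the path crosses the four edges of any one template with the same signed multiplicity.

If this multiplicity is non-zero for some template, then the sum of its four edges is a $1$-cycle of $\Lambda$. This is impossible, since every template contains $a$ but not $a^{-1}$. So all multiplicities vanish, and the path is of the form $ee'e^{-1}e'^{-1}$ for distinct loops $e$ and $e'$ at one vertex. But the only loops of $\Lambda$ come from the subwords $ss^{-1}$ and $s^{-1}s$ of the first two kinds of templates, and there is at most one at each vertex.

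(2) Since $c_1\not\equiv c_2$ modulo $p$, the first two kinds of templates express all $s_is_j^{-1}$ and $s_i^{-1}s_j$ as $a$-words. The third kind then does the same for all $s_ia_ks_j^{-1}$ and $s_i^{-1}a_ks_j$. Hence there is a constant $C_0\geq1$ with the following property.
\begin{itemize}
\item[$(\ast)$] If $\xi$ is an $a$-word, then $s_i^{\pm1}\xi s_j^{\mp1}$ is homotopic across degenerate squares to an $a$-word of length at most $C_0(|\xi|+2)$.
\end{itemize}
In particular, the $a_j$ generate a normal subgroup. In the quotient all $s_j$ are identified, and the remaining relators are those in $R$.

(3) The cover has vertex set $Q$. Fix $q\in Q$ and $s\in S$. In the squares with template $ss^{-1}aa$, the edge $s_j$ starting at $q$ is opposite to the loops $a_{j+c_3-c_1}$ and $a_{j+c_4-c_2}$ at $q$. Since $c_3-c_1\not\equiv c_4-c_2$, all edges starting at $q$ are dual to the same hyperplane. The template $s^{-1}saa$ shows that this hyperplane is also dual to the loops at $qs$. As $S$ generates $Q$, there is only one hyperplane.

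(4) In $\Pi$ replace each letter $s$ of the $u_k$ by $s_0$, and each $r_k$ by the boundary of a square with template $r_ka^{4-|r_k|}$. The resulting word has length at most $4|\Pi|$ and bounds a disc which $\kappa$ maps to the chain $z(\Pi)$. Deleting the $a_j$ and forgetting the indices turns it into a freely trivial word. We can therefore transform it into an $a$-word by at most $|\Pi|$ applications of $(\ast)$. Each of them multiplies the length by at most $C_0$, and degenerate squares do not contribute to the image chain.
\end{proof}

We metrise the squares of $Z$ as regular hyperbolic squares with angles $2\pi/5$. By (1) and the link condition \cite[Chapter II.5]{BriHae}, $Z$ is locally CAT($-1$).

\begin{lemma}\label{lem:Folding}
There are a connected finite cover $X\to Z$, a finite set $V$ and a combinatorial map $\varphi=(\varphi_v)_{v\in V}\colon X\to[-1,1]^V$ to a cube which is injective on the set of edges at each vertex.
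\end{lemma}

\begin{proof}
Let $A<\pi_1(Z)$ be the stabiliser of a hyperplane of $\widetilde Z$. The elements outside $A$ which do not move the carrier of this hyperplane off itself lie in finitely many double cosets of $A$. Since $A$ is quasiconvex, Theorem \ref{thm:Special} provides a finite index subgroup containing $A$ and none of these elements. We do this for one hyperplane in each orbit and take the normal core of the intersection of the resulting subgroups. In the corresponding cover, the ends of edges at any vertex are dual to pairwise distinct hyperplanes. Let $V$ be the set of hyperplanes of this cover. Counting crossings modulo $2$ defines a homomorphism from its fundamental group to $\{\pm1\}^V$. Let $X$ be the cover corresponding to the kernel. The crossing numbers define $\varphi$ on the vertices of $X$, and we extend it over edges and squares.
\end{proof}

We call the elements of $V$ \emph{colours}. An edge of $X$ has colour $v$ if $\varphi_v$ is non-constant on it. Every colour occurs, $|V|\geq2$, and $\varphi$ is injective on each cell. The set $\varphi_v^{-1}(0)$ is the union of the hyperplanes dual to edges of colour $v$.

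\subsection{Definition of thickenings}

The following construction is a variant of the passage from a Davis complex to a right-angled building \cite{Dav}. Let $T_n$ be the tree obtained from $n+1$ copies of $[-1,1]$, indexed by $0,\dots,n$, by identifying their midpoints. It has a centre and $2n+2$ \emph{legs}, which we denote by $(k,+)$ and $(k,-)$. Let $\varepsilon\colon T_n\to[-1,1]$ be the natural map.

\begin{definition}
The \emph{$n$-th thickening} of $X$ is
\[
X_n=\left\{(x,y)\in X\times T_n^V\mid \varepsilon(y_v)=\varphi_v(x)\mbox{ for all }v\in V\right\}.
\]
A \emph{box} is a tuple $U=(U_v)_{v\in V}$ of sets of legs. We denote by $X(U)\subseteq X_n$ the set of all $(x,y)$ such that each $y_v$ is the centre or lies on a leg from $U_v$. We say that $U$ is \emph{two-sided} if each $U_v$ contains legs of both signs. We say that $U$ is \emph{small} if $|U_v|\geq2$ for at most one colour $v$, or if $U_v=\emptyset$ for at least two colours $v$.
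\end{definition}

Observe that $X(U)\cap X(U')=X(U\cap U')$, where boxes are intersected coordinatewise. We have $X=X_0\subseteq X_n$, and the projection $X_n\to X$ is a retraction.

The hyperplanes cut every square of $X$ into four quadrilaterals, each with one angle $2\pi/5$ and three right angles. We pull back this subdivision and its metric to $X_n$. The \emph{chamber} of an original vertex of $X$ is the union of the cells of the subdivision containing it. Chambers are contractible.

\begin{lemma}\label{lem:Thickening}
The complex $X_n$ is connected and locally CAT($-1$), and its links have girth at least $4$. For a box $U$ the following hold:
\begin{enumerate}
\item if $U$ is two-sided, then $X(U)$ is a connected locally convex subcomplex of $X_n$;
\item if $U$ is small, then every loop in $X(U)$ is null-homotopic in $X_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ be two-sided; this includes the case $X(U)=X_n$. Choosing one leg of each sign in every $U_v$ gives a copy of $X$, and these copies cover $X(U)$. Two choices that differ only at one colour give copies which share the hyperplanes of that colour. So $X(U)$ is connected.

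There are three types of vertices in $X(U)$. Over an original vertex of $X$ the link is the same as in $X$. Over the midpoint of an edge $e$ of colour $v$, it is the complete bipartite graph on $U_v$ and the set of squares containing $e$. Over the centre of a square with colours $v$ and $v'$, it is the complete bipartite graph on $U_v$ and $U_{v'}$. In the last two cases all edges have length $\pi/2$. Thus, $X_n$ satisfies the link condition. Moreover, every link of $X(U)$ is either the whole link of $X_n$, or a full subgraph of a link with edges of length $\pi/2$. A geodesic in the link which leaves this subgraph and returns to it has length at least $\pi$. Hence $X(U)$ is locally convex.

Now let $U$ be small. If two of the $U_v$ are empty, then $X(U)$ lies over centres of squares and is finite. Otherwise we can enlarge $U$ so that $U_{v_0}$ consists of all legs for one colour $v_0$, and every other $U_v$ is a single leg. Then $X(U)$ lies over the union of the chambers of those vertices at which the $\varphi_v$ with $v\neq v_0$ have prescribed signs. Two of these chambers meet only if their vertices are joined by an edge of colour $v_0$, and every vertex lies on at most one such edge. So each component of $X(U)$ is either a copy of a chamber, or consists of copies of two adjacent chambers glued along their intersection, which is a tree. In both cases it is contractible.
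\end{proof}

\subsection{Existence of many copies of $X_1$ in general position}

If we choose for each colour a sign-preserving injection from the legs of $T_m$ to the legs of $T_n$, we obtain an embedding $X_m\to X_n$ which commutes with the projections to $X$. Its image is $X(U)$ for a two-sided box $U$, which we call the box of the embedding. We will use three kinds of such embeddings.
\begin{itemize}
\item For $i=(i_v)\in I_n:=\{1,\dots,n\}^V$, let $\alpha_i\colon X_1\to X_n$ be given at the colour $v$ by $(0,\pm)\mapsto(0,\pm)$ and $(1,\pm)\mapsto(i_v,\pm)$. The images of the $\alpha_i$ cover $X_n$.
\item Let $\beta\colon X_1\to X_4$ be given at every colour by
\[
(0,+)\mapsto(1,+),\quad(1,+)\mapsto(2,+),\quad(0,-)\mapsto(3,-),\quad(1,-)\mapsto(4,-).
\]
\item For a tuple $\iota=(\iota_v)$ of injections $\{1,\dots,4\}\to\{1,\dots,n\}$, let $\iota\colon X_4\to X_n$ be given at the colour $v$ by $(0,\pm)\mapsto(0,\pm)$ and $(k,\pm)\mapsto(\iota_v(k),\pm)$.
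\end{itemize}
There are $n^{|V|}$ embeddings $\alpha_i$. The next lemma shows that for large $n$ they are outnumbered by embeddings $\iota\circ\beta$ in general position.

\begin{lemma}\label{lem:Count}
The boxes of $\alpha_i$ and $\iota\circ\beta$ have small intersection for all $i$ and $\iota$. Moreover, there is a constant $\lambda>0$ such that for all $n\geq4$ there are at least $\lambda n^{|V|+1}$ tuples $\iota$ for which the boxes of the $\iota\circ\beta$ have pairwise small intersections.
\end{lemma}

\begin{proof}
At each colour the four legs in the box of $\iota\circ\beta$ have distinct non-zero indices. So at most one of them belongs to the box of $\alpha_i$. This proves the first assertion.

For the second, fix $\iota$, choose $\iota'$ uniformly at random, and let $U$ and $U'$ be the boxes of $\iota\circ\beta$ and $\iota'\circ\beta$. The sets $U'_v$ are independent. The probability that $U_v\cap U_v'\neq\emptyset$ is $O(n^{-1})$, and the probability that $|U_v\cap U'_v|\geq2$ is $O(n^{-2})$. If $U\cap U'$ is not small, then the first event occurs for at least $|V|-1$ colours, and the second occurs for at least two of these. This has probability $O(n^{-|V|-1})$, where the constant only depends on $|V|$. We now choose tuples one at a time. Each choice excludes a proportion $O(n^{-|V|-1})$ of all tuples, which proves the assertion.
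\end{proof}

\section{Finitely presented subgroups from graphs of thickenings}\label{sec:Subgroups}

In this section we prove Theorem \ref{thm:Transfer}. We fix an original vertex of $X\subseteq X_n$ as base point and put $G_n=\pi_1(X_n)$. We denote the composition $X_n\to X\to Z\to K^{(2)}$ by $\kappa$ as well, and we put $N_n=\ker(\kappa_*\colon G_n\to Q)$. All $G_n$ have the same image in $Q$. It has finite index and is therefore of type $F_3$.

The maps $\alpha_i$ and $\iota$ restrict to the identity on $X$. For $\beta$ we choose a path in $X_4$ from the base point to its image under $\beta$, such that the projection of this path to $X$ is a null-homotopic loop. We use the same letters for the induced homomorphisms of fundamental groups. They are injective by Lemma \ref{lem:Thickening}, and they commute with the homomorphisms to $Q$.

\subsection{Presentations of the kernels}

For $J\subseteq V$ let $X^J\subseteq X_1$ be the subcomplex defined by the box which contains all four legs at the colours in $J$, and the legs $(0,\pm)$ at the other colours. Let $N^J=N_1\cap\pi_1(X^J)$. Thus, $N^{\emptyset}=N_0$ and $N^V=N_1$. We write $\widehat X$, $\widehat X^J$ and $\widehat X_n$ for the covers with fundamental groups $N_0$, $N^J$ and $N_n$. The last two are the pullbacks of $\widehat X\to X$.

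\begin{lemma}\label{lem:fg}
The group $N^J$ is finitely generated for every $J\subseteq V$.
\end{lemma}

\begin{proof}
The complex $\widehat X$ is a finite cover of the cover in Lemma \ref{lem:Rips}(3). So $N_0$ is finitely generated and $\widehat X$ has finitely many hyperplanes. We proceed by induction on $|J|$. For $v\notin J$, the complex $\widehat X^{J\cup\{v\}}$ is the double of $\widehat X^J$ along the preimage of $\varphi_v^{-1}(0)$. Since $\widehat X^J$ is a finite union of copies of $\widehat X$, this preimage is a finite union of copies of hyperplanes of $\widehat X$. It therefore has finitely many components, and the fundamental group of the double is finitely generated by the Seifert--van Kampen Theorem.
\end{proof}

We choose finite generating sets $\cA^J$ of the $N^J$ and let $\cA$ be their disjoint union. For $\cA^{\emptyset}$ we make a specific choice. Let $\Delta\subset X$ be the component of the base point in the preimage of the edges $a_j$. By Lemma \ref{lem:Rips}(2) the image of $\pi_1(\Delta)$ in $G_0$ is $N_0$. We let $\cA^\emptyset$ be the basis of $\pi_1(\Delta)$ given by a spanning tree.

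Let $\cB$ be a finite generating set of $G_0\leq G_1$. Applying Lemma \ref{lem:Substitutions} to $N_1\lhd G_1$ gives substitutions $\Phi_w$ and a finite set $\cR\subset F(\cA)$. None of these choices depend on $n$.

Let $\cA_n=\{x^{(i)}\mid x\in\cA,\ i\in I_n\}$, and for $\xi\in F(\cA)$ let $\xi^{(i)}\in F(\cA_n)$ be its copy in the letters $x^{(i)}$. We map $F(\cA_n)$ to $N_n$ by $x^{(i)}\mapsto\alpha_i(x)$. For $i,i'\in I_n$ put $J(i,i')=\{v\mid i_v=i'_v\}$. For $k\geq0$ let $L_n(k)\lhd F(\cA_n)$ be the normal closure of the following finite set of words:
\begin{align}
&x^{(i)}\bigl(x^{(i')}\bigr)^{-1} &&\mbox{for } i,i'\in I_n,\ x\in\cA^{J(i,i')},\label{eq:Glue}\\
&\Phi_w(\rho)^{(i)} &&\mbox{for } i\in I_n,\ \rho\in\cR,\ |w|\leq k.\label{eq:Sub}
\end{align}

\begin{lemma}\label{lem:Presentation}
The map $F(\cA_n)\to N_n$ is surjective with kernel $\bigcup_kL_n(k)$.
\end{lemma}

\begin{proof}
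The preimages of the $\alpha_i(X_1)$ cover $\widehat X_n$, and each is a copy of $\widehat X_1$. Every intersection of some of them is a copy of some $\widehat X^J$, so it is connected and contains the base point. The intersection $\alpha_i(X_1)\cap\alpha_{i'}(X_1)$ is the image of $X^{J(i,i')}$, on which $\alpha_i$ and $\alpha_{i'}$ agree. By the Seifert--van Kampen Theorem, $N_n$ is the free product of the groups $\alpha_i(N_1)$ modulo the relators \eqref{eq:Glue}. The words \eqref{eq:Sub}, for all $k$, are defining relators for the free factors.
\end{proof}

Fix a homomorphism $\widetilde\beta\colon F(\cA)\to F(\cA_4)$ lifting $\beta\colon N_1\to N_4$. Since $\iota\circ\alpha_i=\alpha_{\iota(i)}$ for $i\in I_4$, where $\iota(i)=(\iota_v(i_v))_v$, the homomorphism $\iota\colon N_4\to N_n$ lifts to the map $x^{(i)}\mapsto x^{(\iota(i))}$. Let $\widetilde\beta_\iota\colon F(\cA)\to F(\cA_n)$ be the composition of these two lifts.

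\begin{lemma}\label{lem:Depth}
There is an integer $D\geq 0$, independent of $n$ and $\iota$, such that $\widetilde\beta_\iota(\Phi_w(\rho))\in L_n(D+|w|)$ for all $\rho\in\cR$ and all words $w$ in $\cB^{\pm1}$.
\end{lemma}

\begin{proof}
The lift of $\iota$ maps $L_4(k)$ into $L_n(k)$, because $J(\iota(i),\iota(i'))=J(i,i')$. It thus suffices to find $D$ with $\widetilde\beta(\Phi_w(\rho))\in L_4(D+|w|)$.

For $s\in\cB^{\pm1}$ we extend $\Phi_s$ to $F(\cA_4)$ by $x^{(i)}\mapsto\Phi_s(x)^{(i)}$. Since $\alpha_i(s)=s$ for all $i$, this lifts conjugation by $s$ on $N_4$. Choose $\mu_s\in F(\cA_4)$ representing $\beta(s)s^{-1}\in N_4$. By Lemma \ref{lem:Presentation} we can choose $D$ such that $L_4(D)$ contains $\widetilde\beta(\cR)$ and the images of the words \eqref{eq:Glue} under all $\Phi_s$, and such that
\begin{equation}\label{eq:Intertwine}
\widetilde\beta(\Phi_s(\xi))\equiv\mu_s\,\Phi_s(\widetilde\beta(\xi))\,\mu_s^{-1}\mod L_4(D)
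\end{equation}
for all $s\in\cB^{\pm1}$ and $\xi\in\cA$. Indeed, these are finitely many relations which hold in $N_4$. Both sides of \eqref{eq:Intertwine} are homomorphisms in $\xi$, so it holds for all $\xi\in F(\cA)$. Our choice of $D$ also ensures that $\Phi_s(L_4(k))\subseteq L_4(k+1)$ for all $k\geq D$.

The assertion holds for the empty word. If it holds for $w$, then applying \eqref{eq:Intertwine} to $\xi=\Phi_w(\rho)$ shows that it holds for $sw$.
\end{proof}

\subsection{The groups $G$ and $H$}

\begin{construction}\label{con:Groups}
Let $\mathcal E$ be the set of pairs $e=(i,b)$, where $i\in I_n$ and $b$ is a word of length $D+1$ in $\cB^{\pm1}$. It has $(2|\cB|)^{D+1}n^{|V|}$ elements. We fix $n\geq4$ with $\lambda n\geq(2|\cB|)^{D+1}$. By Lemma \ref{lem:Count} we can choose tuples $\iota_e$ for $e\in\mathcal E$ such that the boxes of the embeddings $\beta_e=\iota_e\circ\beta$ have pairwise small intersections. We write $\widetilde\beta_e$ for $\widetilde\beta_{\iota_e}$.

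Let $W$ be obtained from $X_n$ by attaching a cylinder $X_1\times[0,1]$ for every $e=(i,b)\in\mathcal E$, with one end attached by $\alpha_i$ and the other by $\beta_e$. We call these the $\alpha$-end and the $\beta$-end. Then
\[
G:=\pi_1(W)=\left\langle G_n,\ \tau_e\ \middle|\ \tau_e\beta_e(\gamma)\tau_e^{-1}=\alpha_i(\gamma)\mbox{ for }\gamma\in G_1,\ e=(i,b)\in\mathcal E\right\rangle.
\]
Viewing $b$ as an element of $G_0$, we put $t_e=b\tau_e$, so that
\begin{equation}\label{eq:Stable}
t_e\beta_e(\gamma)t_e^{-1}=\alpha_i(b\gamma b^{-1})\qquad\mbox{for all }\gamma\in G_1.
\end{equation}
We define $H<G$ to be the subgroup generated by $N_n$ and the $t_e$.
\end{construction}

\begin{lemma}\label{lem:Hyperbolic}
The complex $W$ is aspherical, and $G$ is hyperbolic and virtually special.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:Thickening}, $W$ is a graph of compact locally CAT($-1$) spaces whose attaching maps are embeddings onto locally convex subcomplexes. So $W$ is aspherical, $G_n$ is torsion-free and hyperbolic, and the edge groups are quasiconvex in $G_n$. Since the links of $X_n$ have girth at least $4$, it is also a non-positively curved square complex, and $G_n$ is virtually special. By Theorems \ref{thm:Combination} and \ref{thm:Special} it remains to prove acylindricity.

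Consider the vertex of the Bass--Serre tree stabilised by $G_n$. An edge at this vertex is given by an end of one of the cylinders, together with a component of the preimage in $\widetilde X_n$ of the subcomplex to which this end is attached. Suppose that $1\neq\gamma\in G_n$ fixes two distinct edges, the first of which is given by a $\beta$-end. Then $\gamma$ preserves both components. They are closed and convex in a CAT($-1$) space, so both contain the axis of $\gamma$.

If the two edges are given by the same end, then the components are distinct and hence disjoint, which is a contradiction. Otherwise the axis projects to a closed geodesic in $X(U\cap U')$, where $U$ and $U'$ are the boxes of the two ends. The box $U\cap U'$ is small, by Lemma \ref{lem:Count} if the second end is an $\alpha$-end, and by our choice of the $\iota_e$ if it is a $\beta$-end. This contradicts Lemma \ref{lem:Thickening}(2).

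In a segment of length three, the middle edge has its $\beta$-end at an interior vertex. Hence no non-trivial element fixes such a segment.
\end{proof}

\begin{lemma}\label{lem:fp}
The group $H$ has a finite presentation with generators $\cA_n\sqcup\{t_e\mid e\in\mathcal E\}$, whose relators are the words \eqref{eq:Glue}, the words \eqref{eq:Sub} for $k=D$, and the relations
\begin{equation}\label{eq:HNN}
t_e\,\widetilde\beta_e(x)\,t_e^{-1}=\Phi_b(x)^{(i)}\qquad\mbox{for }x\in\cA,\ e=(i,b)\in\mathcal E.
\end{equation}
\end{lemma}

\begin{proof}
The group $G$ is also the HNN extension of $G_n$ with stable letters $t_e$ and relations \eqref{eq:Stable}. We have $N_n\cap\beta_e(G_1)=\beta_e(N_1)$ and $N_n\cap\alpha_i(G_1)=\alpha_i(N_1)$, and $N_1$ is normal in $G_1$. By Lemmas \ref{lem:Britton} and \ref{lem:Presentation}, $H$ is therefore presented by the relations \eqref{eq:HNN} together with all elements of all $L_n(k)$.

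Let $H'$ be the group defined by the finite presentation in the statement. We prove by induction on $k\geq D$ that $L_n(k)$ is trivial in $H'$. For $k=D$ this holds by definition. Assume that it holds for $k$, and let $i\in I_n$, $\rho\in\cR$ and $|w|=k+1$. Write $w=bw'$ with $|b|=D+1$ and $|w'|=k-D$, and let $e=(i,b)$. The relations \eqref{eq:HNN} extend from $\cA$ to all elements of $F(\cA)$. So in $H'$ we have
\[
\Phi_w(\rho)^{(i)}=\Phi_b(\Phi_{w'}(\rho))^{(i)}=t_e\,\widetilde\beta_e(\Phi_{w'}(\rho))\,t_e^{-1}.
\]
By Lemma \ref{lem:Depth} the word $\widetilde\beta_e(\Phi_{w'}(\rho))$ lies in $L_n(k)$ and is thus trivial in $H'$. Hence $L_n(k+1)$ is trivial in $H'$. It follows that $H'=H$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Transfer}}

It remains to establish the lower bound for the Dehn function of the presentation in Lemma \ref{lem:fp}.

\begin{proof}[Proof of Theorem \ref{thm:Transfer}]
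All attaching maps of $W$ commute with the projections to $X$. So $\kappa$ extends to a map $\kappa\colon W\to K^{(2)}$. It collapses the graph $\Delta$ to the base point. Thus, every null-homotopy in $W$ of a based loop in $\Delta$ defines an element of $\pi_2(K^{(2)})$. Since $\pi_2(W)=0$, this element only depends on the class of the loop in $\pi_1(\Delta)=F(\cA^\emptyset)$.

Let $\Pi$ be an identity. The disc from Lemma \ref{lem:Rips}(4) lifts to $X$, and its boundary lifts to a based loop in $\Delta$. This loop is represented by a word $\omega\in F(\cA^{\emptyset})$ of length at most $C_1^{|\Pi|}$. It is null-homotopic in $W$, and every null-homotopy defines the element $z(\Pi)$.

Let $Y$ be the presentation complex of $H$. Fix $i\in I_n$ and let $Y_0\subset Y$ be the union of the edges $x^{(i)}$ with $x\in\cA^\emptyset$. Choose a based map $\eta\colon Y\to W$ which induces the inclusion $H\to G$ and sends these edges to the corresponding loops in $\Delta$. The map $\kappa\circ\eta$ is constant on $Y_0$ and sends every edge in $\cA_n$ to a null-homotopic loop. It is therefore homotopic relative to $Y_0$ to a cellular map $\psi\colon Y\to K^{(2)}$ which collapses all edges in $\cA_n$. Every relator of $H$ becomes freely trivial when the letters from $\cA_n$ are deleted. Hence the lift of $\psi$ maps each $2$-cell of $\widetilde Y$ to a $2$-cycle of $\widetilde K$. Up to translation there are only finitely many of these cycles, so their volumes are bounded by a constant $C_2$.

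The word $\omega^{(i)}$ is trivial in $H$. It bounds a van Kampen diagram in $Y$ with at most $\delta_H(|\omega|)$ two-cells. The image of this diagram under $\eta$ is a null-homotopy of $\omega$ in $W$, so its image under $\psi$ represents $z(\Pi)$. Thus, $z(\Pi)$ is a sum of at most $\delta_H(|\omega|)$ cycles of volume at most $C_2$, and
\[
\Vol(z(\Pi))\leq C_2\cdot\delta_H(|\omega|).
\]
Together with Lemmas \ref{lem:Hyperbolic} and \ref{lem:fp} this proves the theorem, for any integer $C\geq\max\{C_1,C_2\}$.
\end{proof}

\section{Groups of type $F_3$ with large filling volumes}\label{sec:Collatz}

To apply Theorem \ref{thm:Transfer} we need short identities of large volume. Groups whose second order Dehn functions are iterated exponentials were constructed by Barnard, Brady and Dani \cite{BBD}. Young \cite{You} showed that the filling volumes of general $2$-cycles need not have a computable bound, but his cycles are not spheres. Here we construct spheres whose volumes exceed a given computable function. We obtain them from a finitely presented subgroup $\Gamma$ of a group $M$ of type $F$, together with loops that are hard to fill in $\Gamma$ and easy to fill in $M$.

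\subsection{Existence of slowly terminating Collatz maps}

\begin{definition}
A map $g\colon\Z\to\Z$ is a \emph{Collatz map} if there are positive integers $m$ and $m_0,\dots,m_{m-1}$ such that $g(j+mk)=g(j)+m_jk$ for all $0\leq j<m$ and $k\in\Z$. It \emph{terminates} in a finite set $E\subset\Z$ if $g(E)\subseteq E$ and every forward orbit meets $E$. In this case we denote by $\theta(n)$ the least $k\geq0$ with $g^k(n)\in E$.
\end{definition}

The next lemma combines Conway's encoding of counter machines \cite{Con} with the existence of slow machines that halt from every configuration. Such machines are also used in \cite{KMS}.

\begin{lemma}\label{lem:Collatz}
For every computable function $h\colon\N\to\N$ there are a terminating Collatz map and a positive integer $P$ such that $\theta(2^iP)\geq h(i)$ for all $i\in\N$.
\end{lemma}

\begin{proof}
Recall that a counter machine has finitely many counters with values in $\N$ and finitely many states, one of which is the halting state. In any other state it either increments a counter and moves to a prescribed state, or tests if a counter is positive, decrements it if so, and moves to a state depending on the result. There is a counter machine $\mathcal M$ which, started with $i$ in its input counter and $0$ elsewhere, halts with $h(i)$ in another counter \cite{Min}. This takes at least $h(i)$ steps.

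We add four counters, called \emph{memory}, \emph{bound}, \emph{fuel} and \emph{spare}, and consider the following program.
\begin{itemize}
\item[(a)] Empty fuel, spare and all counters of $\mathcal M$. Increment bound.
\item[(b)] Copy memory to the input counter of $\mathcal M$ and bound to fuel, using spare to restore their values.
\item[(c)] Run $\mathcal M$ from its initial state, decrementing fuel before each step. Halt if $\mathcal M$ halts, and return to (a) if fuel is empty.
\end{itemize}
Each loop within (a), (b) or (c) decrements a counter which it never increments. So from any configuration the new machine halts or reaches the start of (a). From then on memory has the same value in every round, while bound increases. Hence the machine halts from every configuration. If it is started at (a) with $i$ in memory, then it halts only after a complete run of $\mathcal M$ on the input $i$.

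Number the states by $0,\dots,P-1$, with $0$ the start of (a). Assign distinct primes to the counters, with $2$ assigned to memory. Write each integer as $Ps+q$ with $s\in\Z$ and $0\leq q<P$, and define $g(Ps+q)$ as follows.
\begin{itemize}
\item If $q$ increments the counter with prime $\ell$ and moves to $q'$, the value is $P\ell s+q'$.
\item If $q$ tests the counter with prime $\ell$, moving to $q'$ if it is positive and to $q''$ if not, the value is $Ps/\ell+q'$ if $\ell\mid s$, and $Ps+q''$ otherwise.
\item If $q$ is the halting state $q_h$, the value is $P\lfloor s/2\rfloor+q_h$.
\end{itemize}
This is a Collatz map, with $m$ the product of $P$ and all primes used. For $s\neq0$ it simulates the machine, the counters being the exponents of the primes in $s$. After the machine halts, $s$ is reduced to $0$ or $-1$. So $g$ terminates in $E=\{0,\dots,P-1\}\cup\{q_h-P\}$. The orbit of $2^iP$ avoids $E$ until the machine has halted, so $\theta(2^iP)\geq h(i)$.
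\end{proof}

\subsection{Groups defined by Collatz maps}

Fix a Collatz map $g$ which terminates in $E$. Let $A=F(x,a)\times F(y,b)$, and let $B$ be the kernel of the homomorphism $\chi\colon A\to\Z$ with $\chi(x)=1$, $\chi(y)=-1$ and $\chi(a)=\chi(b)=0$. Put $u=xy$. Then $B$ is the semidirect product of $\langle u\rangle$ with the direct product of the two free groups on $\{u^nau^{-n}\}_{n\in\Z}$ and $\{u^nbu^{-n}\}_{n\in\Z}$. Hence
\[
B=\langle u,a,b\mid r_n,\ n\in\Z\rangle,\qquad\mbox{where } r_n=[u^nau^{-n},b].
\]
The presentation complex $Y_B$ is aspherical, since collapsing the $u$-line in its infinite cyclic cover gives a product of two roses.

For $j\in\Z$ and $l\geq1$ let $\psi_{j,l}$ be the injective endomorphism of $A$ given by
\[
x\mapsto x^l,\qquad y\mapsto y^l,\qquad a\mapsto x^jax^{-j},\qquad b\mapsto b.
\]
Since $\chi\circ\psi_{j,l}=l\chi$, we have $B\cap\psi_{j,l}(A)=\psi_{j,l}(B)$. On $B$ it is given by the substitution $u\mapsto u^l$, $a\mapsto u^jau^{-j}$, $b\mapsto b$, which takes the word $r_k$ to $r_{j+lk}$ up to free reduction. We define
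\[
M=\left\langle A,\ t_0,\dots,t_{m-1}\ \middle|\ t_j\,\psi_{j,m}(\gamma)\,t_j^{-1}=\psi_{g(j),m_j}(\gamma)\mbox{ for }\gamma\in A,\ 0\leq j<m\right\rangle.
\]
This group is of type $F$, because $A$ is. Let $\Gamma<M$ be generated by $B$ and the $t_j$. By Lemma \ref{lem:Britton} it is presented on $u,a,b,t_0,\dots,t_{m-1}$ by all $r_n$ together with the relations
\begin{equation}\label{eq:Gamma}
t_j\,\psi_{j,m}(\gamma)\,t_j^{-1}=\psi_{g(j),m_j}(\gamma)\qquad\mbox{for }\gamma\in\{u,a,b\},\ 0\leq j<m.
\end{equation}
The relations \eqref{eq:Gamma} imply that $t_jr_nt_j^{-1}=r_{g(n)}$ whenever $n\equiv j$ modulo $m$. Since $g$ terminates in $E$, the relations \eqref{eq:Gamma} and the $r_n$ with $n\in E$ form a finite presentation of $\Gamma$. Let $Y_\Gamma$ be its presentation complex.

\begin{lemma}\label{lem:Area}
Every integral $2$-chain $c$ in $\widetilde Y_\Gamma$ whose boundary is the loop $r_n$ has $\ell^1$-norm at least $\theta(n)$.
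\end{lemma}

\begin{proof}
We realise each $\psi_{j,l}$ by a cellular self-map of $Y_B$ which takes the $2$-cell $r_k$ to the $2$-cell $r_{j+lk}$. Attaching to $Y_B$ one cylinder $Y_B\times[0,1]$ for each $t_j$ gives a $3$-dimensional classifying space $Y^+$ for $\Gamma$, which contains $Y_\Gamma$. Let $\sigma_0$ be the lift of the $2$-cell $r_n$ with the same boundary as $c$. Then $\sigma_0-c=\partial d$ for a $3$-chain $d$ in $\widetilde Y^+$.

Consider the directed graph whose vertices are the lifts of the $2$-cells $r_k$, $k\in\Z$, and whose edges are the $3$-cells of $\widetilde Y^+$. Each $3$-cell is a product of a $2$-cell with $[0,1]$ and leads from a lift of some $r_k$ to a lift of $r_{g(k)}$. Every vertex has exactly one outgoing edge. View $d$ as a $1$-chain in this graph. Up to an overall sign, its boundary is the sum of $\sigma_0$ and a combination of lifts of cells $r_k$ with $k\in E$.

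Let $\sigma_0,\sigma_1,\dots$ be the directed path starting at $\sigma_0$. For $0\leq k<\theta(n)$ let $\Omega_k$ be the set of vertices whose directed path contains $\sigma_k$. It contains $\sigma_0$, and since $g(E)\subseteq E$ it contains no lift of a cell indexed by $E$. Moreover, $\sigma_{k+1}\notin\Omega_k$, because $\theta$ decreases strictly along orbits outside $E$. Thus, the edge from $\sigma_k$ to $\sigma_{k+1}$ is the only edge with exactly one endpoint in $\Omega_k$. Summing the coefficients of the boundary of $d$ over $\Omega_k$ shows that this edge has coefficient $\pm1$ in $d$.

These $\theta(n)$ three-cells lie in distinct lifts of the cylinders, since they have distinct heights with respect to the homomorphism $\Gamma\to\Z$ which kills $B$ and maps all $t_j$ to $1$. In each of these lifts the part of $d$ has the form $d'\times[0,1]$ for a non-zero $2$-chain $d'$ in $\widetilde Y_B$. As $\widetilde Y_B$ is a contractible $2$-complex, $\partial d'\neq0$. Up to sign, $\partial d'\times[0,1]$ is the part of $c$ in the interior of this lift. So the support of $c$ contains at least $\theta(n)$ cells.
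\end{proof}

\begin{theorem}\label{thm:Spheres}
Let $Q=\langle M,\tau\mid \tau\gamma\tau^{-1}=\gamma\mbox{ for }\gamma\in\Gamma\rangle$. Then $Q$ is of type $F_3$. For a suitable choice of $K$ there are identities $\Pi_n$, $n\geq1$, with $|\Pi_n|=O(n^4)$ and $\Vol(z(\Pi_n))\geq\theta(n)$.
\end{theorem}

\begin{proof}
Extend $Y_\Gamma$ to a classifying space $K_\Gamma$ by adding cells of dimension at least $3$. Choose a finite presentation of $M$ whose generators include those of $\Gamma$, and extend its presentation complex in the same way to a classifying space $K_M$ with finitely many $3$-cells. Let $K$ be obtained by attaching both ends of $K_\Gamma\times[0,1]$ to $K_M$ by a cellular map extending the inclusion of $1$-skeleta. Then $K$ is a classifying space for $Q$ with finite $3$-skeleton. Its $2$-skeleton is the presentation complex obtained from that of $M$ by adding $\tau$ and its commutators with the generators of $\Gamma$.

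The word $r_n$ has length $O(n)$ and is trivial in $A$, which has quadratic Dehn function. By van Kampen's Lemma it is freely equal to a product $\Xi$ of $O(n^2)$ conjugates of relators of $M$ and their inverses, with conjugators of length $O(n^2)$. The annulus $r_n\times[0,1]$ expresses $\tau r_n\tau^{-1}r_n^{-1}$ as a product $\Xi'$ of $O(n)$ conjugates of commutation relators and their inverses, with conjugators of length $O(n)$. Thus,
\[
\Pi_n=\Xi'\cdot\Xi\cdot\tau\,\Xi^{-1}\tau^{-1}
\]
is an identity of length $O(n^4)$, where in the last factor we conjugate term by term. The part of $z(\Pi_n)$ outside the lifts of $K_M$ is the annulus $r_n\times[0,1]$, which lies in a single lift $\widetilde K_\Gamma\times[0,1]$.

Let $d$ be a $3$-chain with boundary $z(\Pi_n)$. Its part in the interior of this lift is $c\times[0,1]$ for a $2$-chain $c$ in $\widetilde Y_\Gamma$, and comparing boundaries gives $\partial c=\pm r_n$. By Lemma \ref{lem:Area} the norm of $d$ is at least $\theta(n)$.
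\end{proof}

\subsection{Proof of Theorem \ref{thm:Main}}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
We may assume that $f$ is non-decreasing. Let $e(i)=2^{2^{2^i}}$ and define the computable function $h(i)=i\cdot f(e(i+1))$. Apply Lemma \ref{lem:Collatz} to $h$, and let $Q$ be the group from Theorem \ref{thm:Spheres} for the resulting Collatz map. The identities $\Pi_{2^iP}$ have length $O(16^i)$ and volume at least $h(i)$.

Let $H<G$ be the groups which Theorem \ref{thm:Transfer} provides for $Q$. Then $H$ is finitely presented, $G$ has all the required properties, and there is an integer $C$ such that
\[
h(i)\leq C\cdot\delta_H\bigl(C^{16^i}\bigr)\qquad\mbox{for all }i.
\]
For all large $i$ we have $i\geq C$ and $e(i)\geq C^{16^i}$. Given a sufficiently large $n$, choose $i$ with $e(i)\leq n<e(i+1)$. Then
\[
\delta_H(n)\geq\delta_H(e(i))\geq\frac{h(i)}{C}\geq f(e(i+1))\geq f(n).
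\]
Hence $f\preccurlyeq\delta_H$.
\end{proof}

\end{document}
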